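\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\bbE}{\mathbb E}
\newcommand{\bbP}{\mathbb P}
\newcommand{\bbR}{\mathbb R}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\bP}{\mathbf P}
\newcommand{\bQ}{\mathbf Q}
\newcommand{\oP}{\overline{\mathbf P}}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cG}{\mathcal G}
\newcommand{\cS}{\mathcal S}
\newcommand{\sZ}{\mathsf Z}
\newcommand{\sX}{\mathsf X}
\newcommand{\tf}{\mathtt F}
\newcommand{\ind}{\mathbf 1}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\gl}{\lambda}
\newcommand{\gep}{\varepsilon}

\begin{document}

\title[Pinning on a defect line with bulk disorder]{Pinning on a defect line with bulk disorder:\\ marginal relevance without exact solvability}
\author{Claude}
\date{Autonomous unpublished manuscript}

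\begin{abstract}
We consider the continuum directed polymer in dimension $1+1$, in a space-time white noise which is either Gaussian or Poissonian with a general distribution of weights. We add an attractive potential of strength $h$ along a line. This perturbation is marginal: over a time $t$, the reward collected by a typical path and the fluctuations due to the noise are both expected to be of order $t^{1/3}$. We prove that the polymer is pinned for every $h>0$, whatever the intensity of the noise. This confirms a prediction made in the physics literature in the 1990s. The analogous statement was proved by Basu, Sidoravicius and Sly for two exactly solvable models at zero temperature. Our proof uses neither exact formulas nor an invariant measure. The fluctuation estimates that it requires are derived from an integration by parts along translations of the noise.
\\[6pt]
\textit{Mathematics Subject Classification: 60K35, 60K37, 82B44, 82D60.}
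\\
\textit{Keywords: Directed polymer, defect line, localization transition, marginal relevance, L\'evy noise, KPZ equation.}
\end{abstract}

\maketitle

\section{Introduction}

In the absence of disorder, a directed polymer in dimension $1+1$ is pinned by an arbitrarily weak attractive line, because the underlying walk is recurrent. Whether this remains true in a disordered system is usually predicted by comparing two exponents, as in the Harris criterion \cite{Harris}. The difficult cases are the \emph{marginal} ones, in which the exponents are equal. The outcome then depends on a small effect which accumulates over many scales.

One such case occurs when the disorder lives on the line itself. It was settled by Berger and Lacoin \cite{BL}, who characterized the marginal models whose critical point is shifted, and computed the logarithmic asymptotics of the shift predicted in \cite{DHV}.

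\medskip

A second marginal case occurs when the disorder fills the whole plane. Without the defect, a polymer of length $t$ is expected to wander at distance $t^{2/3}$, and its energy to fluctuate by $t^{1/3}$. A typical path then spends a time $t^{1/3}$ near a given line, so the reward and the fluctuations have the same order. Renormalization group arguments \cite{TL,HN,KL} predict that the defect always wins. In the language of particle systems this is the slow bond problem of Janowsky and Lebowitz \cite{JL}. The prediction was long disputed: series expansions support it \cite{CLST}, while simulations suggested a positive threshold \cite{HTdN}.

The closest rigorous results that we know of are the following.
\begin{itemize}
\item Basu, Sidoravicius and Sly \cite{BSS} proved the prediction for exponential and Poissonian last passage percolation. Their proof rests on moderate deviation estimates which come from the exact solvability of these two models.
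\item Sarkar, Sly and Zhang \cite{SSZ} proved that in the exponential model, the effect of the defect is smaller than any power of its strength.
\item For the lattice polymer at small inverse temperature $\beta$, Alexander and Y{\i}ld{\i}r{\i}m \cite{AY} proved pinning when the reward per contact exceeds a constant times $\beta^2$. Arbitrarily weak defects are left open there.
\end{itemize}

The aim of this paper is to prove the prediction at positive temperature and without exact solvability. We work with the continuum polymer in L\'evy noise, also introduced by Berger and Lacoin \cite{BL2}. This family of models is parametrized by a measure on $(0,\infty)$, and no exact solution is known for it. We also cover its Gaussian limit, the KPZ equation, which is the setting of the field-theoretic predictions.

\section{Model and results}

\subsection{The directed polymer in white noise}

Let $g_t(x)=(2\pi t)^{-1/2}e^{-x^2/2t}$. We consider two kinds of noise $\xi$, with law $\bbP$. For each of them, and for $s<t$ and $x,x'\in\bbR$, there is a random finite measure $\cZ_{s,t}^{x,x'}$ on continuous paths $\gamma$ with $\gamma_s=x$ and $\gamma_t=x'$.

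\smallskip
\emph{Poisson noise.} Let $\nu$ be a measure on $(0,\infty)$ such that
\[
\mu:=\int w\,\nu(\mathrm dw)<\infty\qquad\text{and}\qquad \beta^2:=\int w^2\,\nu(\mathrm dw)<\infty .
\]
The atoms $(t_i,z_i,w_i)$ of $\xi$ form a Poisson process of intensity $\mathrm dt\dd z\,\nu(\mathrm dw)$. We set
\begin{equation}\label{defZ}
\cZ_{s,t}^{x,x'}:=e^{-\mu(t-s)}\sum_{k\ge0}\ \sum_{s<t_1<\dots<t_k<t}\ \prod_{i=1}^k w_i\prod_{i=0}^{k}g_{t_{i+1}-t_i}(z_{i+1}-z_i)\ \mathbf W_{(t_i,z_i)_i}.
\end{equation}
The inner sum runs over $k$-tuples of atoms, $(t_0,z_0)=(s,x)$ and $(t_{k+1},z_{k+1})=(t,x')$. The measure $\mathbf W$ is the law of the concatenated Brownian bridges through these points. We refer to \cite{BL2,BCL} for this model.

\smallskip
\emph{Gaussian noise.} Here $\xi$ is $\beta$ times a standard white noise, and $\cZ_{s,t}^{x,x'}$ is the unnormalized continuum polymer of \cite{AKQ}.

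\smallskip
In both cases the total mass $Z_{s,t}(x,x')$ is the fundamental solution of $\partial_tZ=\frac12\partial_x^2Z+\xi Z$, with $\xi$ centered. We write $\bP_{s,t}^{x,x'}$ for the normalized measure and $\oP_{s,t}^{x,x'}$ for the joint law of the noise and the path. The same symbols denote expectations.

\subsection{Adding a defect line}

Let $V:\bbR\to\bbR$ be bounded, measurable and compactly supported, with $\int V=1$. It may change sign. For $h\in\bbR$, the partition function and the free energy are
\[
Z_t^h:=\int_\bbR\cZ_{0,t}^{0,x}\Big[e^{h\int_0^tV(\gamma_s)\dd s}\Big]\dd x,
\qquad
\tf(h):=\liminf_{t\to\infty}\frac1t\,\bbE\log Z_t^h .
\]
We say that the polymer is \emph{pinned} if $\tf(h)>\tf(0)$. For $h=0$ the $\liminf$ is a limit, see Section \ref{sec:apriori}. By convexity in $h$, pinning therefore implies that the polymer spends on average a positive fraction of its time in the support of $V$.

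\subsection{Results}

\begin{theorem}\label{main}
For each of the noises above and each potential $V$ as above,
\[
\tf(h)>\tf(0)\qquad\text{for all } h>0 .
\]
If moreover $V\ge0$, then $\tf(h)=\tf(0)$ for $h\le0$, so that the critical point is $h_c=0$.
\end{theorem}

There is no smallness assumption on the noise. In terms of growth, the theorem says that any localized source, however weak, increases the asymptotic speed of the KPZ equation.

\medskip

The proof uses two estimates on the model without defect. Given a continuous function $D$, let $\xi^D(s,z):=\xi(s,z+D(s))$. This noise has the same law as $\xi$.

\begin{proposition}\label{shift}
Let $D$ be continuous on $[0,t]$ and piecewise affine with $k$ pieces. For $|\theta|\le1$,
\[
\bbE\bigg[\bigg(\frac{Z_{0,t}(0,0)[\xi^D]}{Z_{0,t}(0,0)[\xi]}\bigg)^{\theta}\,\bigg]\le\exp\big(k\beta^2\|D\|_\infty\,\theta^2\big).
\]
\end{proposition}

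The bound does not depend on $t$, and this leads to the exponents $1/3$ and $2/3$ as upper bounds. Define $X$ by
\[
Z_{s,t}(x,x')=g_{t-s}(x'-x)\exp\big(\tf(0)(t-s)+X_{s,t}(x,x')\big),
\]
and write $\|U\|:=\inf\{r>0:\bbE e^{|U|/r}\le2\}$.

\begin{proposition}\label{apriori}
There is a constant $C$ such that for all $t\ge3$ and $d,r\ge1$:
\begin{itemize}
\item[(i)] $\|X_{0,t}(0,0)\|\le Ct^{1/3}$;
\item[(ii)] $\big\|\sup_{|x|,|x'|\le d}|X_{0,t}(x,x')-X_{0,t}(0,0)|\,\big\|\le C\sqrt d$;
\item[(iii)] with $\oP_{0,t}^{0,0}$-probability at least $1-Ce^{-r^2/C}$,
\[
|\gamma_s-\gamma_{s'}|\le r\,t^{2/3}\big(|s-s'|/t\big)^{3/5}+r\,t^{1/2}\qquad\text{for all }s,s'\in[0,t].
\]
\end{itemize}
\end{proposition}

For Gaussian noise these exponents are known from the exact solution and from the Brownian invariant measure \cite{ACQ,BQS}. Since our problem is marginal, it matters that the bounds contain no logarithmic correction.

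\subsection{Open questions}

The difference $\tf(h)-\tf(0)$ is predicted to vanish like $e^{-c/h}$, see \cite{HN,CLST}. We do not prove this: our argument is by contradiction, and gives no useful rate. We also do not treat the nearest-neighbor lattice polymer of \cite{AY}, for which the symmetry \eqref{girsanov} below is not available, nor the borderline case $\int V=0$.

\subsection{About the proof}

Assume that some $h>0$ does not pin. By Proposition \ref{apriori}, a defect can then raise the expected logarithm of the partition function at time $n$ by at most $Cn^{1/3}$. We contradict this by showing that each of $c\log n$ scales contributes $cn^{1/3}$, on average over the position of the defect. The contribution of a scale comes from cheap detours towards a line that the polymer does not visit. This scheme is that of \cite{BSS}, and it is carried out in Section \ref{sec:scales}.

The main task is to produce the detours in a model about which so little is known. We proceed in three steps, in Sections \ref{sec:onescale} and \ref{sec:lemmas}.
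\begin{itemize}
\item[(i)] Between two \emph{deterministic} points, a small uniform force $\delta$ creates a detour. Its mean cost is of order $\delta^2$, by the statistical tilt symmetry \cite{SVBO}, and its mean reward is at least of order $\delta^{5/3}$.
\item[(ii)] If there is no pinning, the polymer must zigzag at every scale. Straightening a zigzag by a shift of the noise shows that small boxes of very large weight have positive probability.
\item[(iii)] By planting two such boxes, we force a long polymer to pass close to two prescribed points, between which (i) applies.
\end{itemize}

Propositions \ref{shift} and \ref{apriori} are proved in Section \ref{sec:fluct}. The idea of combining an integration by parts in the noise with a cancellation between two polymers comes from the work of Gu and Quastel \cite{GQ} on the invariant measure of the KPZ equation. For Poisson noise we obtain an inequality rather than an identity. The error is a Wronskian, which we identify with the rate at which two polymers meet for the first time, as in \cite{KM}.

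\subsection{Notations and elementary properties}\label{sec:facts}

Constants $c,C>0$ may depend on the noise, on $V$ and on $h$. A \emph{slab} is a time interval, identified with the corresponding strip. We use the following standard properties.

\smallskip
\emph{Markov property and locality.} The kernels $Z_{s,t}$ satisfy the Chapman--Kolmogorov equation, and the polymer is the associated Markov process. The weight of the paths which stay in a region depends only on the noise in that region.

\smallskip
\emph{Shifts.} By the Cameron--Martin formula, for $D$ piecewise smooth,
\begin{equation}\label{girsanov}
\cZ_{s,t}^{x,x'}[\xi^D]\big[\phi(\gamma+D)\big]
=\cZ_{s,t}^{x+D(s),\,x'+D(t)}[\xi]\Big[\phi(\gamma)\,e^{\int\dot D\dd\gamma-\frac12\int\dot D^2}\Big].
\end{equation}
Taking $D$ affine, we see that $X_{s,t}$ is a stationary field on $\bbR^2$. Also, changing the endpoints amounts, in law, to adding an affine function to the path.

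\smallskip
\emph{Monotonicity.} The kernels are totally positive of order two \cite{KM}:
\[
Z(x,y)Z(\tilde x,\tilde y)\ge Z(x,\tilde y)Z(\tilde x,y)\qquad\text{if } x\le\tilde x,\ y\le\tilde y .
\]
Hence the law of the path is stochastically increasing in each endpoint. This remains true if the other endpoint is integrated against a non-negative weight.

\smallskip
\emph{Local bound.} Uniformly for $t$ in compact subsets of $(0,\infty)$,
\begin{equation}\label{local}
\bbE\exp\Big(\sup_{|x|,|x'|\le1}|\log Z_{0,t}(x,x')|\Big)\le C .
\end{equation}

For Gaussian noise we refer to \cite{AKQ,MF,AJRS}. For Poisson noise, total positivity is inherited from the heat kernel through the Cauchy--Binet formula. For \eqref{local}, the term $k=0$ of \eqref{defZ} gives a deterministic lower bound. The expected supremum of the $k$-th term is at most $C\mu^k\int t_1^{-1/2}(t-t_k)^{-1/2}\dd t_1\cdots\mathrm dt_k$, which is summable in $k$.

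\section{Summation over scales}\label{sec:scales}

\subsection{A finite-volume criterion}

For a slab $S=[s,t]$, the effect of a defect placed at position $y$ is
\[
\Delta_S^y(x,x'):=\log\bP_{s,t}^{x,x'}\Big[e^{h\int_SV(\gamma_u-y)\dd u}\Big].
\]
We write $\Delta_S^y(\gamma)$ for $\Delta_S^y(\gamma_s,\gamma_t)$. Brackets $\langle\cdot\rangle$ denote the average over $(x,x')\in[0,1]^2$.

\begin{lemma}\label{criterion}
For all $h,y\in\bbR$ and $t\ge1$,
\[
t\,\tf(h)\ge\big\langle\bbE\log Z_{0,t}+\bbE\Delta_{[0,t]}^y\big\rangle .
\]
\end{lemma}

\begin{proof}
Write a large time as $T=r+mt$ with $r\in[1,1+t)$. Restrict $Z_T^h$ to paths which are in $[-y,1-y]$ at the times $r+jt$, $0\le j\le m$. Apply Jensen's inequality to the integral over these $m+1$ positions. By translation invariance, each slab of length $t$ contributes the right-hand side. The first slab contributes a bounded amount, by \eqref{local}.
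\end{proof}

As $y\to\infty$ we have $\Delta^y_{[0,t]}\to0$ boundedly. With Proposition \ref{apriori}(i), this gives $\tf(h)\ge\tf(0)$ for every real $h$, and the second assertion of Theorem \ref{main} follows.

\medskip

\emph{Until the end of Section \ref{sec:lemmas}, we fix $h>0$ and assume that $\tf(h)=\tf(0)$.} Lemma \ref{criterion} and Proposition \ref{apriori}(i) then give, for all $y$ and all $t\ge3$,
\begin{equation}\label{nopin}
\big\langle\bbE\Delta_{[0,t]}^y\big\rangle\le-\bbE X_{0,t}(0,0)+\log t+C\le C't^{1/3}.
\end{equation}

By Proposition \ref{apriori}(iii), we can fix $M$ such that for $x,x'\in[0,1]$ and $t\ge3$,
\begin{equation}\label{defM}
\oP_{0,t}^{x,x'}\big(\max|\gamma|>Mt^{2/3}\big)\le\frac1{10\|V\|_1}\le\frac1{10}.
\end{equation}
The integral $\int_{|y|\le3Mt^{2/3}}\int_0^tV(\gamma_s-y)\dd s\dd y$ is always at least $-t\|V\|_1$. For large $t$, it equals $t$ when $\max|\gamma|\le Mt^{2/3}$. Hence
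\begin{equation}\label{firstorder}
\int_{|y|\le3Mt^{2/3}}\oP_{0,t}^{x,x'}\Big[\int_0^tV(\gamma_s-y)\dd s\Big]\dd y\ge\frac t2 .
\end{equation}
By Jensen's inequality, $\Delta^y_{[0,t]}\ge h\bP[\int_0^tV(\gamma_s-y)\dd s]$. Integrating \eqref{nopin} over $y$, we find $a>0$ such that
\begin{equation}\label{deficit}
\bbE X_{0,t}(0,0)\le-2a\,t^{1/3}\qquad\text{for all large }t .
\end{equation}

\subsection{The gain at one scale}

At scale $\gl$, energies are of order $\gl$, distances of order $\gl^2$ and durations of order $\gl^3$. Let $0<\eta<1<B$. For a slab $S$ of duration $\gl^3$, set
\begin{equation}\label{defG}
\begin{split}
I_S(\gamma)&:=\big\{y\ :\ \eta\gl^2\le y-\gamma_u\le2B\gl^2\ \text{ for all }u\in S\big\},\\
\cG_S(\gamma)&:=\int_{I_S(\gamma)}\big(\Delta_S^y(\gamma)\big)^+\dd y .
\end{split}
\end{equation}
Thus $\cG_S$ measures the gain from lines that $\gamma$ stays away from during $S$.

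\begin{proposition}\label{onescale}
There exist $\eta,B,c>0$ such that the following holds for all large $n$, all $\gl\in[n^{0.30},n^{0.32}]$ and all $x,x'\in[0,1]$. There is a deterministic family $\cS_\gl$ of disjoint slabs of duration $\gl^3$ in $[0,n]$ such that
\[
\sum_{S\in\cS_\gl}\oP_{0,n}^{x,x'}\Big[\cG_S(\gamma)\,\ind_{\{|\gamma_{\min S}|\le2Mn^{2/3}\}}\Big]\ge c\,n .
\]
\end{proposition}

\subsection{Proof of Theorem \ref{main} from Proposition \ref{onescale}}

Fix $Q$ with $Q^2>2B/\eta$, and consider the scales $\gl_j=Q^jn^{0.30}\le n^{0.32}$, $j\ge0$. There are at least $c\log n$ of them. The union $\cS$ of the families $\cS_{\gl_j}$ has at most $Cn^{1/10}$ elements.

Fix $y$ and write $\bP=\bP_{0,n}^{x,x'}$. For any subfamily $\mathcal A\subset\cS$ of pairwise disjoint slabs, the Markov property gives
\begin{equation}\label{family}
e^{\Delta_{[0,n]}^y}=\bP\Big[\exp\Big(h\int_{[0,n]\setminus\bigcup\mathcal A}V(\gamma_u-y)\dd u+\sum_{S\in\mathcal A}\Delta_S^y(\gamma)\Big)\Big].
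\end{equation}
Let $\mathcal A(\gamma)$ be the set of $S\in\cS$ with $y\in I_S(\gamma)$ and $\Delta_S^y(\gamma)>0$. These slabs are pairwise disjoint, because the intervals $[\eta\gl_j^2,2B\gl_j^2]$ are. For large $n$, the function $V(\gamma_u-y)$ vanishes on them.

We sum \eqref{family} over the at most $2^{|\cS|}$ families, and keep for each path only the term $\mathcal A=\mathcal A(\gamma)$. Jensen's inequality then yields
\[
\Delta_{[0,n]}^y\ge h\bP\Big[\int_0^nV(\gamma_u-y)\dd u\Big]+\sum_{S\in\cS}\bP\Big[\ind_{\{y\in I_S(\gamma)\}}\big(\Delta_S^y(\gamma)\big)^+\Big]-Cn^{1/10}.
\]
Take expectations and integrate over $|y|\le3Mn^{2/3}$. This range contains $I_S(\gamma)$ whenever $|\gamma_{\min S}|\le2Mn^{2/3}$. By \eqref{firstorder} and Proposition \ref{onescale},
\[
\int_{|y|\le3Mn^{2/3}}\big\langle\bbE\Delta_{[0,n]}^y\big\rangle\dd y\ge c\,n\log n-Cn^{23/30}.
\]
By \eqref{nopin} the left-hand side is at most $Cn$. This is a contradiction for large $n$. \qed

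\section{The one-scale estimate: proof of Proposition \ref{onescale}}\label{sec:onescale}

In this section and the next, \emph{time is measured in units of $\gl^3$ and space in units of $\gl^2$}. The parameter $\gl$ is always taken large after all other parameters have been fixed. We set
\[
\sX_{s,t}(x,x'):=\gl^{-1}X_{\gl^3s,\gl^3t}(\gl^2x,\gl^2x').
\]
After removing the factor $e^{\tf(0)\gl^3(t-s)}$, which does not affect the polymer measure, the kernel in these units is
\begin{equation}\label{scaled}
\sZ_{s,t}(x,x')=\sqrt{\frac{\gl}{2\pi(t-s)}}\ \exp\Big(\gl\Big[\sX_{s,t}(x,x')-\frac{(x-x')^2}{2(t-s)}\Big]\Big).
\end{equation}
The exponent in \eqref{girsanov} is multiplied by $\gl$.

\subsection{Three ingredients}

The following lemmas are proved in Section \ref{sec:lemmas}. The first says that the polymer cannot often visit places where a rare event occurs.

\begin{lemma}\label{perco}
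There exist $p_0,C_0>0$ with the following property. Consider $N$ consecutive slabs with durations in $[1,10]$, and the polymer across them, with endpoints in $[0,1]$. Let $z_{k-1}$ and $z_k$ be the integer parts of its positions at the two ends of slab $k$. Let $E_{k,z}$, $z\in\bbZ$, be events of probability at most $p_0$ which depend only on the noise in slab $k$. Then
\[
\sum_{k=1}^N|z_k-z_{k-1}|\le C_0N\qquad\text{and}\qquad\sum_{k=1}^N\ind_{E_{k,z_{k-1}}}\le\frac N4
\]
with $\oP$-probability tending to $1$ as $N,\gl\to\infty$, uniformly in the other data.
\end{lemma}

The second provides detours between deterministic points. Given a slab $S$ of duration $1$, we call $x\in\bbZ$ \emph{good} if
\[
\bP_S^{u,v}[\cG_S]\ge c_1\gl^3\qquad\text{for almost all }u,v\in[x-\eta,x+\eta].
\]
Here $\cG_S$ is the quantity \eqref{defG}, computed in the original units.

\begin{lemma}\label{good}
One can choose $\eta,B,c_1>0$ such that the following holds. For each $p>0$ there is an integer $J$ such that, for all large $\gl$, one of the sites $1,\dots,J$ is good with probability at least $1-p$.
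\end{lemma}

We fix these values of $\eta,B,c_1$. Let $m$ be a large integer. A \emph{layer} is a slab of duration $1/m$, and its \emph{box at $x$} is the part within distance $\eta/4$ of $x$. Restrict the kernel \eqref{scaled} across the layer to the paths which stay in the box, and integrate over both endpoints. We call the box \emph{heavy} if the result is at least $\exp(\gl m^{1/4})$.

\begin{lemma}\label{heavy}
There exists $C_1$ such that, for all large $m$ and then all large $\gl$, a box is heavy with probability at least $\pi_m:=e^{-C_1m}$.
\end{lemma}

\subsection{Forcing the polymer through two boxes}

We call a slab \emph{$K$-regular at $x$} if
\[
|\sX(u,v)|\le K+|u-x|+|v-x|\qquad\text{for all }u,v\in\bbR .
\]
Consider a slab of duration $1/m$ with $m\ge1$. Cover $\bbR^2$ by squares of side $m^{-2/3}$, and apply Proposition \ref{apriori}(i)--(ii) in each square. For $K\ge10$ this gives
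\begin{equation}\label{regular}
\bbP(\text{the slab is not $K$-regular at }x)\le Cm^{4/3}e^{-cKm^{1/3}}.
\end{equation}
The right-hand side tends to $0$ as $K\to\infty$, uniformly in $m$.

We call a layer \emph{tame at $x$} if it satisfies two conditions.
\begin{itemize}
\item It is $m^{3/4}$-regular at $x$.
\item The polymers across it from $x+\eta/2$ to $x+\eta/2$, and from $x-\eta/2$ to $x-\eta/2$, each avoid the box with probability at least $3/4$.
\end{itemize}
By \eqref{regular} and Proposition \ref{apriori}(iii),
\begin{equation}\label{tame}
\bbP(\text{the layer is not tame at }x)\le Ce^{-cm^{13/12}} .
\end{equation}
For large $m$ this is much smaller than $\pi_m^2$.

\medskip

A \emph{block} $[t_0,t_5]$ consists of five slabs $[t_i,t_{i+1}]$, of durations $1$, $1/m$, $1$, $1/m$, $1$. Consider a polymer $\bP$ with fixed endpoints, whose time interval contains the block in its interior. We say that $x$ is \emph{accessible} if the five slabs are $K$-regular at $x$ and
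\begin{equation}\label{access}
\bP\big(|\gamma_{t_0}-x|\le K,\ |\gamma_{t_5}-x|\le K\big)\ge e^{-\gl}.
\end{equation}
Let $\xi'$ be obtained from $\xi$ by resampling independently the two boxes at $x$. Primes refer to this noise.

\begin{lemma}\label{pins}
Given $K$, the following holds for all large $m$ and then all large $\gl$. Suppose that $x$ is accessible for $\xi$. Suppose that for $\xi'$ both boxes are heavy and both layers are tame at $x$. Then
\[
\bP'\big(|\gamma_{t_2}-x|\le\eta,\ |\gamma_{t_3}-x|\le\eta\big)\ge\tfrac12 .
\]
\end{lemma}

\begin{proof}
We take $x=0$. We write $A\lesssim A'$ if $A\le e^{K'\gl}A'$, where $K'$ depends on $K$ but not on $m$. Let $F_j(z)$ be the partition function from the starting point of the polymer to $(t_j,z)$, and $G_j(z)$ the one from $(t_j,z)$ to its final point. The total partition function is $\sZ=\int F_jG_j$. We abbreviate $\sZ_{t_i,t_j}$ to $\sZ_{ij}$, and set
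\[
\alpha:=\int_{-K}^KF_0,\qquad\tilde\alpha:=\int_{-K}^KG_5 .
\]

\emph{Step 1: the original noise.} The quantity $\exp(\gl\sX_{t_i,t_j}(u,v))$ is the average of $\exp(\gl\sum_l\sX_{t_l,t_{l+1}})$ along a Brownian bridge from $u$ to $v$ with diffusion constant $1/\gl$. Regularity therefore gives $|\sX_{t_i,t_j}(u,v)|\le C(K+|u|+|v|)$ for all $i<j$. With \eqref{access}, we obtain
\begin{equation}\label{p1}
\sZ\lesssim\alpha\tilde\alpha,\qquad\text{and}\qquad F_1\gtrsim\alpha,\quad G_4\gtrsim\tilde\alpha\quad\text{on }[-2,2].
\end{equation}
For $j=1,2$ we have $t_5-t_j\ge2$, so that $G_j(z)\gtrsim\tilde\alpha e^{-\gl z^2/3}$ for all $z$. Hence
\begin{equation}\label{p2}
\int F_j(z)e^{-\gl z^2/3}\dd z\lesssim\alpha,\qquad j=1,2 .
\end{equation}
Since $\sZ_{23}(z,u)\lesssim e^{-\gl z^2/3}$ for $|u|\le1$, it follows that
\begin{equation}\label{p3}
F_3\lesssim\alpha\quad\text{on }[-1,1].
\end{equation}

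\emph{Step 2: the boxes have a short range.} The functions $F_1$, $\sZ_{23}$ and $G_4$ are not affected by the resampling. We claim that
\begin{equation}\label{p4}
F_2'(u)\le2F_2(u)\quad\text{and}\quad G_3'(u)\le2G_3(u)\qquad\text{for }|u|\ge\eta .
\end{equation}
By symmetry it is enough to treat $F_2'$ and $u\ge\eta$. For large $m$ and all $z\le\eta/2$, tameness gives
\[
\sZ_{12}'(z,\eta)\le\exp\big(-\gl m\eta^2/10-\gl z^2/3\big).
\]
By \eqref{p2}, these values of $z$ contribute $\lesssim\alpha e^{-\gl m\eta^2/10}$ to $F_2'(\eta)=\int F_1(z)\sZ_{12}'(z,\eta)\dd z$. On the other hand, $F_2'(\eta)\gtrsim\alpha e^{-\gl m^{3/4}}$ by \eqref{p1}.

So the polymer in $\xi'$ which ends at $(t_2,\eta)$ has $\gamma_{t_1}\ge\eta/2$ with probability at least $3/4$. By tameness and monotonicity, it passes to the right of the box with probability at least $9/16$. By monotonicity again, the same holds for every endpoint $u\ge\eta$. Paths which avoid the box have the same weight in $\xi$ and $\xi'$, and \eqref{p4} follows.

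\emph{Step 3: conclusion.} Using the heavy boxes, \eqref{p1} and the regularity of the middle slab, we get
\begin{equation}\label{p5}
F_3'\gtrsim\alpha e^{\gl m^{1/4}}\ \text{ on }[-1,1],\qquad\sZ'\gtrsim\alpha\tilde\alpha e^{2\gl m^{1/4}} .
\end{equation}
By \eqref{p4}, the weight in $\xi'$ of the paths with $|\gamma_{t_2}|>\eta$ is at most
\[
2\int F_3G_3'\le4\sZ+2\int_{-\eta}^\eta F_3G_3'\lesssim e^{-\gl m^{1/4}}\sZ' .
\]
The last inequality uses \eqref{p1}, \eqref{p3}, \eqref{p5} and $\sZ'=\int F_3'G_3'$. For large $m$, this weight is thus at most $\sZ'/4$. The same argument with time reversed applies to $\gamma_{t_3}$.
\end{proof}

\subsection{Proof of Proposition \ref{onescale}}

Cut the time interval into $N$ slabs. All of them are blocks, except the last one, whose duration is in $[1,10]$. Then $N\ge n/(10\gl^3)$, which tends to infinity with $n$. We call \emph{interior} all slabs but the first and the last. The family $\cS_\gl$ consists of the middle slabs $[t_2,t_3]$ of the interior blocks.

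In a given block, call $x\in\bbZ$ \emph{ready} if:
\begin{itemize}
\item[(a)] $x$ is good for the middle slab;
\item[(b)] the five slabs are $K$-regular at $x$;
\item[(c)] conditionally on $\xi$, the probability that one of the two layers is not tame at $x$ for $\xi'$ is at most $\pi_m^2/2$.
\end{itemize}
These conditions depend only on the noise in the block. By \eqref{tame} and Markov's inequality, the probability that (c) fails tends to $0$ as $m\to\infty$.

Let $E_{k,z}$ be the event that none of $z+1,\dots,z+J$ is ready in block $k$. We choose first $J$ by Lemma \ref{good}, then $K\ge J+4C_0+10$ by \eqref{regular}, and then $m$, so that $\bbP(E_{k,z})\le p_0$ and Lemmas \ref{heavy} and \ref{pins} apply.

By Lemma \ref{perco} and \eqref{defM}, the following holds with $\oP$-probability at least $1/2$. At least $N/3$ interior blocks have a ready site $x$, with $|x|\gl^2\le\frac32Mn^{2/3}$, which is within distance $K$ of both $\gamma_{t_0}$ and $\gamma_{t_5}$. Summing over interior blocks $k$ and sites $x$ in this range, we get
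\[
\sum_{k,x}\bbE\Big[\ind_{\{x\text{ ready}\}}\,\bP\big(|\gamma_{t_0}-x|\le K,\ |\gamma_{t_5}-x|\le K\big)\Big]\ge\frac N6 .
\]
The cases in which \eqref{access} fails contribute at most $n^2e^{-\gl}$ to this sum. Therefore
\[
\sum_{k,x}\bbP(x\text{ is ready and accessible in block }k)\ge\frac N7 .
\]

Suppose that $x$ is ready and accessible. Heaviness depends only on the noise inside the boxes. So by Lemma \ref{heavy} and (c), the assumptions of Lemma \ref{pins} hold with conditional probability at least $\pi_m^2/2$. The site $x$ remains good for $\xi'$, and $\xi'$ has the same law as $\xi$. Hence
\[
\sum_{k,x}\oP\big(x\text{ good},\ |\gamma_{t_2}-x|\le\eta,\ |\gamma_{t_3}-x|\le\eta\big)\ge\frac{\pi_m^2}{28}\,N .
\]
For a given $k$ these events are disjoint, since our choice of $\eta$ below satisfies $\eta<1/2$. On each of them, the conditional expectation of $\cG_{[t_2,t_3]}$ given $\xi$, $\gamma_{t_2}$ and $\gamma_{t_3}$ is at least $c_1\gl^3$. As $N\gl^3\ge n/10$, the proposition follows. \qed

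\section{Proofs of the three lemmas}\label{sec:lemmas}

\subsection{Proof of Lemma \ref{perco}}

For a sequence of integers $\mathbf z=(z_k)$ with $z_0$ fixed, set
\[
L(\mathbf z):=\sum_k|z_k-z_{k-1}|,\qquad R(\mathbf z):=\sum_k\ind_{E_{k,z_{k-1}}} .
\]
Let $Y_k(\mathbf z)$ be the supremum of the field $\sX$ of slab $k$ over $[z_{k-1},z_{k-1}+1]\times[z_k,z_k+1]$. By Proposition \ref{apriori} and stationarity, $\bbE e^{2c_0Y_k}\le C$ for some $c_0>0$.

Let $b>0$ and $p_0:=e^{-2c_0b}$. Independence of the slabs and the Cauchy--Schwarz inequality give
\[
\bbE\sum_{\mathbf z}\exp\Big(c_0\Big[\sum_kY_k+bR-\tfrac12L\Big]\Big)\le C^N,
\]
where $C$ does not depend on $b$. So with probability at least $1-2^{-N}$, the square bracket is at most $C'N$ for all $\mathbf z$.

The quadratic term in \eqref{scaled} for slab $k$ is at least $2|z_k-z_{k-1}|-C$. On the event above, the paths associated with $\mathbf z$ therefore have total weight at most
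\[
\exp\big(\gl\,[\,C_2N-bR-\tfrac32L\,]\big),
\]
where $C_2$ does not depend on $b$. The sequences with $bR+\frac12L\ge(C_2+3)N$ contribute at most $e^{-3\gl N}\sum_{\mathbf z}e^{-\gl L}\le e^{-2\gl N}$. By Proposition \ref{apriori}(i), the total weight exceeds $e^{-\gl N}$ with probability tending to $1$. We conclude by taking $b=4(C_2+3)$ and $C_0=2(C_2+3)$. \qed

\subsection{The polymer zigzags}

This is where \eqref{deficit} is used.

\begin{lemma}\label{zigzag}
There exists $\kappa>0$ such that, with $\oP_{0,m}^{0,0}$-probability tending to $1$ as $m,\gl\to\infty$,
\begin{equation}\label{zig}
\kappa m\le\sum_{k=1}^m|\gamma_k-\gamma_{k-1}|\le(C_0+1)m .
\end{equation}
\end{lemma}

\begin{proof}
The upper bound follows from Lemma \ref{perco}. By \eqref{deficit} and Proposition \ref{apriori}(ii), we can fix $\gep\in(0,1/2)$ such that $\bbE\sup_{[-\gep,\gep]^2}\sX_{0,1}\le-a$ for large $\gl$.

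To a path we associate integers $z_k$, with $z_0=0$, as follows. If $|\gamma_k-\gep z_{k-1}|\le\gep$, we set $z_k=z_{k-1}$. Otherwise $z_k$ is the integer nearest to $\gamma_k/\gep$. Thus $|\gamma_k-\gep z_k|\le\gep$ for all $k$. Between two successive changes of $z$, the path moves by some $d>\gep/2$, and $\gep z$ moves by at most $d+\gep\le3d$. So if the lower bound in \eqref{zig} fails, then $L(\mathbf z)\le3\kappa m/\gep$. The number of such sequences is at most $e^{\vartheta m}$, where $\vartheta\to0$ as $\kappa\to0$.

Fix one of these sequences, and add up the suprema of $\sX_{k-1,k}$ over the corresponding squares of side $2\gep$. The summands are independent, have mean at most $-a$, and have uniform exponential tails. So the sum exceeds $-am/2$ with probability at most $e^{-cm}$.

Choose $\kappa$ so that $\vartheta\le c/2$. With probability at least $1-e^{-cm/2}$, the paths which violate the lower bound have total weight at most $e^{\vartheta m}\gl^{m/2}e^{-\gl am/2}$. By Proposition \ref{apriori}(i), $\sZ_{0,m}(0,0)\ge e^{-\gl am/4}$ with probability tending to $1$.
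\end{proof}

\subsection{Proof of Lemma \ref{heavy}}

Let $m$ and $\gl$ be large. With $\bbP$-probability at least $1/2$, we have $\sX_{0,m}(0,0)\ge-\kappa^2m/8$, and \eqref{zig} has $\bP_{0,m}^{0,0}$-probability at least $1/2$.

Given a path satisfying \eqref{zig}, round each $\gamma_k$ to the nearest point of $\frac\kappa2\bbZ$, and let $D$ be the linear interpolation of these values. Then $D(0)=D(m)=0$, and $D$ belongs to a deterministic set $\mathcal D$ with at most $e^{Cm}$ elements. Writing $\nabla$ for the increments over unit slabs, we have
\[
\int\dot D\dd\gamma-\frac12\int\dot D^2=\frac12\sum_k(\nabla\gamma_k)^2-\frac12\sum_k(\nabla\gamma_k-\nabla D_k)^2\ge\frac38\kappa^2m .
\]
On the event above, \eqref{girsanov} thus gives
\[
\sum_{D\in\mathcal D}\exp\big(\gl\,\sX_{0,m}(0,0)[\xi^D]\big)\ge\tfrac12e^{\gl\kappa^2m/4}.
\]
For large $\gl$, one of the terms is at least $e^{\gl\kappa^2m/5}$. Each $\xi^D$ has the law of $\xi$, so a union bound yields
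\[
\bbP\big(\sX_{0,m}(0,0)\ge\kappa^2m/5\big)\ge e^{-Cm}.
\]
We apply this at scale $\gl m^{-2/3}$. In the units of scale $\gl$, it reads
\[
\bbP\big(\sX_{0,1/m}(0,0)\ge\kappa^2m^{1/3}/5\big)\ge e^{-Cm}.
\]

Now let both endpoints range over $[0,\gl^{-2}]$. By Proposition \ref{apriori}(ii), $\sX_{0,1/m}$ varies by at most $1$ on this square, except with probability $Ce^{-c\gl}$. By Proposition \ref{apriori}(iii), the probability that the polymer leaves the box, averaged over the square, is at most $1/2$, except with probability $Ce^{-cm^{4/3}}$. Both exceptional probabilities are negligible compared with $e^{-Cm}$. So with probability at least $e^{-Cm}/2$, the integrated weight of the box is at least $\gl^{-4}\exp(\gl[\kappa^2m^{1/3}/5-1])$. This exceeds $\exp(\gl m^{1/4})$. \qed

\subsection{Proof of Lemma \ref{good}}

Let $S=[0,1]$. For a small $\delta>0$ set
\[
\eta:=\delta^2,\qquad B:=\delta^{-1/6},\qquad D(t):=\tfrac\delta2\,t(1-t),\qquad A(\gamma):=\int_0^1\gamma_t\dd t .
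\]
Let $\bQ^{u,v}$ be the probability measure proportional to $e^{\gl\delta A}\,\bP^{u,v}$. By \eqref{girsanov}, it is the law of $\gamma+D$ when $\gamma$ is the polymer in the noise $\xi^D$. In particular it is stochastically increasing in $u$ and $v$. We write $\bP_\pm$ and $\bQ_\pm$ for the measures with both endpoints at $\pm\eta$.

\smallskip
\emph{Step 1: a lower bound on the gain.} Let $|u|,|v|\le\eta$, and drop the superscripts. By Jensen's inequality, the relative entropy of $\bQ$ with respect to $\bP$ is at most $\gl\delta(\bQ[A]-\bP[A])$. The entropy inequality then gives, for a defect at the rescaled position $y$,
\begin{equation}\label{entropy}
\Delta_S^{\gl^2y}\ge h\gl^3\,\bQ\Big[\int_0^1V\big(\gl^2(\gamma'_t-y)\big)\dd t\Big]-\gl\delta\big(\bQ[A]-\bP[A]\big),
\end{equation}
where $\gamma'$ denotes the path under $\bQ$. For a path $\gamma$ with $\min\gamma\ge-B$, let
\[
\chi(y):=\min\big(1,\ (y-\max\gamma-\eta)/\eta,\ B-y\big)^+ .
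\]
This function is $1/\eta$-Lipschitz, and its support lies in $[0,B]\cap\gl^{-2}I_S(\gamma)$. Since $\int V=1$, we have $\gl^2\int\chi(y)V(\gl^2(z-y))\dd y=\chi(z)+o(1)$ as $\gl\to\infty$, uniformly in $z$ and $\gamma$. Set
\[
T(\gamma,\gamma'):=\int_0^1\ind_{\{\gamma'_t\ge\max\gamma+2\eta\}}\dd t .
\]
Then $\int_0^1\chi(\gamma'_t)\dd t\ge T-\ind_{\{\max\gamma'>B-1\}}$.

Integrate \eqref{entropy} against $\gl^2\chi(y)\dd y$ and average over $\gamma$. Note that $T$ is decreasing in $\gamma$ and increasing in $\gamma'$. By monotonicity in the endpoints, we obtain $\gl^{-3}\bP^{u,v}[\cG_S]\ge\Upsilon-o(1)$, where
\begin{multline*}
\Upsilon:=h\,(\bP_+\otimes\bQ_-)[T]-h\,\bQ_+(\max\gamma'>B-1)\\
-h\,\bP_-(\min\gamma<-B)-B\delta\big(\bQ_+[A]-\bP_-[A]\big).
\end{multline*}

\smallskip
\emph{Step 2: the mean of $\Upsilon$ is positive.} In this step, $c$ and $C$ do not depend on $\delta$. Apply Lemma \ref{zigzag} with a fixed large $m$, at scale $\gl m^{-1/3}$. Together with reflection symmetry, it shows that $\oP_{0,1}^{0,0}(\max\gamma\ge c)\ge1/4$. By Proposition \ref{apriori}(iii), with probability at least $1/8$ the maximum is then attained at a time in $[c',1-c']$. Hence
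\[
\oP_{0,1}^{0,0}\big[\max(\gamma+D)-\max\gamma\big]\ge c\delta .
\]
Let $\mathrm E$ denote expectation under $\bbE[\bP_+\otimes\bQ_-]$. The last inequality gives
\[
\mathrm E\big[\max\gamma'-\max\gamma-2\eta\big]\ge c\delta-4\eta .
\]
Within a time $T$ of its maximum, $\gamma'$ takes a value at most $\max\gamma+2\eta$. By Proposition \ref{apriori}(iii),
\[
\max\gamma'-\max\gamma-2\eta\le Y\big(T^{3/5}+\gl^{-1/2}\big),
\]
where $Y$ has uniform Gaussian tails. H\"older's inequality now gives $\mathrm E[T]\ge c\delta^{5/3}$, for small $\delta$ and large $\gl$.

By symmetry, $\bbE\,\bQ_+[A]=\eta+\delta/12$ and $\bbE\,\bP_-[A]=-\eta$. Altogether,
\[
\bbE\Upsilon\ge c\,\delta^{5/3}-Ce^{-cB^2}-C\delta^{11/6}.
\]
We fix $\delta<1/2$ so small that the right-hand side is positive, and we call it $3c_1$.

\smallskip
\emph{Step 3: decorrelation.} Let $\Upsilon_x$ be the translate of $\Upsilon$ by $x$. For large $\gl$, the site $x$ is good as soon as $\Upsilon_x\ge2c_1$. Define $\Upsilon_x^R$ by conditioning the four measures on staying within distance $R$ of $x$. By Proposition \ref{apriori}(iii), $\Upsilon_x$ is bounded in $L^2$, and $\Upsilon_x^R\to\Upsilon_x$ in $L^2$ as $R\to\infty$, both uniformly in $\gl$. By locality, $\Upsilon_x^R$ and $\Upsilon_{x'}^R$ are independent when $|x-x'|>2R$. Hence the variance of $J^{-1}\sum_{x=1}^J\Upsilon_x$ tends to $0$ as $J\to\infty$, uniformly in $\gl$. Chebyshev's inequality concludes the proof. \qed

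\section{Fluctuation estimates}\label{sec:fluct}

We return to the original units. There is no defect in this section, and the only earlier result that we use is Lemma \ref{criterion} with $h=0$.

\subsection{A bound on Wronskians}

For functions of the space variable $z$, write $W(f,\tilde f):=f\,\partial_z\tilde f-\tilde f\,\partial_zf$.

\begin{lemma}\label{wronsk}
Consider two point-to-point polymers across a slab $[s_0,s_1]$, in the same Poisson noise. Let $p(s,\cdot)$ and $q(s,\cdot)$ be the densities of their positions at time $s$. Then almost surely
\[
\int_{s_0}^{s_1}\!\!\int_\bbR|W(p,q)|\dd z\dd s\le2 .
\]
\end{lemma}

\begin{proof}
Let the polymers start at $x\le\tilde x$. Write $p=FG/Z$ and $q=\tilde F\tilde G/\tilde Z$. Here $F,\tilde F$ are the partition functions from the starting points to $(s,z)$, and $G,\tilde G$ those from $(s,z)$ to the final points. Then
\[
Z\tilde Z\,W(p,q)=W(F,\tilde F)\,G\tilde G+F\tilde F\,W(G,\tilde G).
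\]
By time reversal, it suffices to show that $\iint|W(F,\tilde F)|\,G\tilde G\le Z\tilde Z$. For almost every $(s,z)$, the series \eqref{defZ} and its derivative in $z$ converge absolutely, since they do so in expectation. By Fatou's lemma, we may thus assume that there are finitely many atoms.

Let $u(z,\tilde z):=F(z)\tilde F(\tilde z)-F(\tilde z)\tilde F(z)$. By total positivity, $u\ge0$ for $z<\tilde z$, and so $W(F,\tilde F)\ge0$. Set
\[
H(s):=\iint_{z<\tilde z}u(z,\tilde z)\,G(z)\tilde G(\tilde z)\dd z\dd\tilde z\ \ge0 .
\]
This is the weight of the pairs of paths which have not met before time $s$. We have $H\le Z\tilde Z$, since $u(z,\tilde z)\le F(z)\tilde F(\tilde z)$.

Between the times of the atoms, $u$ solves the forward heat equation and vanishes on the diagonal, while $G\otimes\tilde G$ solves the adjoint equation. Green's formula gives
\[
H'(s)=-\int W(F,\tilde F)\,G\tilde G\dd z .
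\]

It remains to see that $H$ is continuous at the time of an atom $(t_i,z_i,w_i)$. Compute $u$, $G$ and $\tilde G$ at time $t_i$ without this atom. Both one-sided limits of $H$ equal the integral of $u\,G\otimes\tilde G$ over $\{z<\tilde z\}$ with respect to $(\mathrm dz+w_i\delta_{z_i})^{\otimes2}$. Indeed, the term of order $w_i^2$ cancels in $u$ just after $t_i$, and it tends to $0$ just before $t_i$ because $u(z_i,z_i)=0$. Integrating $H'$ finishes the proof.
\end{proof}

\subsection{Proof of Proposition \ref{shift}}

Replacing $(\xi,D)$ by $(\xi^D,-D)$ inverts the ratio, so we may assume $\theta\in[0,1]$. We first treat Poisson noise. For $\tau\in[0,1]$ set
\[
Z_\tau:=Z_{0,t}(0,0)[\xi^{\tau D}],\qquad\varphi(\tau):=\bbE\big[(Z_\tau/Z_0)^\theta\big].
\]
The atoms of $\xi^{\tau D}$ are at positions $z_i-\tau D(t_i)$, so that $\partial_\tau Z_\tau=-\sum_iD(t_i)\,\partial_{z_i}Z_\tau$. Differentiating a heat kernel in \eqref{defZ} produces, in expectation, a factor $C(t_{i+1}-t_i)^{-1/2}$, which is integrable. So the differentiated series converges absolutely in $L^1(\bbP)$, uniformly in $\tau$. Since $Z_\tau$ is bounded below by a positive constant, $\varphi$ is absolutely continuous and can be differentiated term by term.

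Adding an atom $(s,z,w)$ to $\xi$ multiplies $Z_0$ by $1+wp(s,z)$ and $Z_\tau$ by $1+wq(s,z)$. Here $p(s,\cdot)$ is the density of $\gamma_s$ for the polymer in $\xi$, and $q(s,\cdot)$ is the density of $\gamma_s+\tau D(s)$ for the polymer in $\xi^{\tau D}$. The Mecke formula therefore gives
\begin{equation}\label{mecke}
\varphi'(\tau)=-\bbE\Big[\Big(\frac{Z_\tau}{Z_0}\Big)^{\theta}\int_0^t\!\mathrm ds\,D(s)\int\!\nu(\mathrm dw)\int_\bbR(1+wp)^{-\theta}\,\partial_z(1+wq)^\theta\dd z\Big].
\end{equation}

For almost every $s$, the functions $p,q$ and their derivatives in $z$ are integrable. So $z\mapsto(p,q)$ is a closed rectifiable curve in $[0,\infty)^2$, which starts and ends at the origin. The last integral in \eqref{mecke} is that of the form $\omega=(1+wp)^{-\theta}\,\mathrm d(1+wq)^\theta$ along this curve. We have $\mathrm d\omega=\phi\dd p\wedge\mathrm dq$, where
\[
|\phi|=\theta^2w^2(1+wp)^{-\theta-1}(1+wq)^{\theta-1}\le\theta^2w^2 .
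\]
By the Poincar\'e lemma, $\omega$ differs by an exact form from
\[
\Big(\int_0^1r\,\phi(rp,rq)\dd r\Big)(p\dd q-q\dd p).
\]
Hence the integral is at most $\frac12\theta^2w^2\int|W(p,q)|\dd z$ in absolute value.

By \eqref{girsanov}, $q$ is the density of a polymer in the \emph{same} noise $\xi$, reweighted by a function of its positions at the breakpoints of $D$. On each of the $k$ pieces, $p$ and $q$ are thus mixtures of point-to-point densities. By Lemma \ref{wronsk} and bilinearity, $\int_0^t\int|W(p,q)|\le2k$. We conclude that
\[
\varphi'\le k\beta^2\|D\|_\infty\theta^2\,\varphi ,
\]
and the result follows since $\varphi(0)=1$.

For Gaussian noise, take $\nu=\beta^2\gep^{-2}\delta_\gep$ and let $\gep\to0$. The variables $Z_0$ and $Z_1$ have chaos expansions in the centered noise. These converge in $L^2$, and their kernels do not depend on $\gep$ and are those of the Gaussian model. Truncate the expansions and approximate the kernels by step functions. The central limit theorem then shows that $(Z_0,Z_1)$ converges in law to its Gaussian counterpart. The bound passes to the limit by Fatou's lemma. \qed

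\subsection{Proof of Proposition \ref{apriori}}\label{sec:apriori}

\emph{Proof of (iii).} For a time interval of length $\ell$, let $\sigma$ be the value of $\gamma$ at the midpoint minus the average of its values at the two ends. Let $D$ be the tent function of height $b$ on this interval, which has at most four pieces. Then $\int\dot D\dd\gamma-\frac12\int\dot D^2=(4b\sigma-2b^2)/\ell$. By \eqref{girsanov},
\[
\bP_{0,t}^{0,0}(\sigma\ge b)\le e^{-2b^2/\ell}\,Z_{0,t}(0,0)[\xi^D]\big/Z_{0,t}(0,0)[\xi].
\]
We use $\min(1,x)\le x^\theta$ with $\theta=\min(1,b/(4\beta^2\ell))$. Proposition \ref{shift} gives
\[
\oP_{0,t}^{0,0}(|\sigma|\ge b)\le2\exp\Big(-\min\Big(\frac{b^2}\ell,\frac{b^3}{4\beta^2\ell^2}\Big)\Big).
\]
So, outside an event of probability $Ce^{-cr^2}$, every dyadic interval of length $\ell=2^{-j}t$ has $|\sigma|\le r\sqrt{j+1}\,(\ell^{2/3}+\ell^{1/2})$. Expanding $\gamma$ in tent functions, we get
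\[
|\gamma_s-\gamma_{s'}|\le2r\sum_{j\ge0}\sqrt{j+1}\,\big((2^{-j}t)^{2/3}+(2^{-j}t)^{1/2}\big)\min\Big(1,\frac{2^j|s-s'|}t\Big),
\]
which implies (iii).

\medskip
\emph{Proof of (ii).} Write $X=X_{0,t}$. Proposition \ref{shift} with $D$ affine gives
\begin{equation}\label{incr}
\|X(P)-X(P')\|\le C\sqrt d\qquad\text{for }P,P'\in\bbR^2,\ |P-P'|_\infty\le d,\ d\ge1 .
\end{equation}
Chaining along dyadic sublattices bounds the supremum over integer points of $[-d,d]^2$ by $C\sum_{2^j\le d}2^{j/2}\log(2+d2^{-j})\le C\sqrt d$ in norm. It remains to prove (ii) for $d=1$, since the maximum over $Cd^2$ unit squares then adds only $C\log(2+d)$.

For $P=(x,x')\in[-1,1]^2$ set
\[
e^{f(P)}:=\iint g_1(x-z)\,Z_{1,t-1}(z,z')\,g_1(z'-x')\dd z\dd z' ,
\]
and let $\rho_P$ be the probability measure proportional to the integrand. Let
\[
\zeta(z,z'):=2|\tf(0)|+\sup_{|x|\le1}|X_{0,1}(x,z)|+\sup_{|x'|\le1}|X_{t-1,t}(z',x')| .
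\]
This field is independent of $\rho_P$, and $\bbE e^{\zeta(z,z')}\le C$ by \eqref{local} and stationarity. By Jensen's inequality,
\begin{equation}\label{fZ}
|\log Z_{0,t}(P)-f(P)|\le\log\rho_P[e^\zeta].
\end{equation}
For fixed $P$, the right-hand side has bounded norm. Let $f^*$ be the maximum of $f$ over the four corners of the square. By \eqref{incr} and \eqref{fZ}, $\|f^*-f(0)\|\le C$.

The function $f(P)+|P|^2/2$ is convex, so the oscillation of $f$ on the square is at most $2(f^*-f(0))+C$. Moreover, the integrand at $P$ is at most $C$ times the sum of the integrands at the corners. Hence
\[
\rho_P[e^\zeta]\le Ce^{f^*-f(P)}\sum_{P'\text{ corner}}\rho_{P'}[e^\zeta].
\]
So the supremum over $P$ of \eqref{fZ} has bounded norm, and (ii) follows.

\medskip
\emph{Proof of (i).} Write $X_t=X_{0,t}(0,0)$. Let $d=rt^{2/3}$ with $r\ge1$. Restrict $Z_{0,t}(0,0)$ and $Z_{0,t}(d,d)$ to paths which stay at distance less than $d/2$ from their starting point. The two restricted partition functions are independent and have the same law. By (iii), each is at least half of the unrestricted one, except with probability $Ce^{-cr^2}$. By Proposition \ref{shift} with $\theta=\pm ct^{-1/3}$,
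\[
\bbP\big(|X_{0,t}(d,d)-X_t|>rt^{1/3}\big)\le2e^{-cr}.
\]
Thus $X_t$ and an independent copy of it differ by more than $rt^{1/3}+4\log2$ with probability at most $Ce^{-cr}$. This gives $\|X_t-\bbE X_t\|\le Ct^{1/3}$.

It remains to bound the mean. Lemma \ref{criterion} with $h=0$ gives $\bbE X_t\le C\log t$. By (ii) and a sum over dyadic values of $d$,
\[
X_{0,t}(0,z)\le X_t+t^{1/3}\big(Y+|z|t^{-2/3}\big)\qquad\text{for all }z,
\]
where $\bbE Y\le C$. The same holds for the other endpoint. We insert these bounds into
\[
e^{X_{2t}}=\int g_{t/2}(z)\,e^{X_{0,t}(0,z)+X_{t,2t}(z,0)}\dd z,\qquad Z_t^0=e^{\tf(0)t}\int g_t(z)\,e^{X_{0,t}(0,z)}\dd z .
\]
Using also Jensen's inequality for the lower bound, we obtain
\[
\bbE X_{2t}\le2\bbE X_t+Ct^{1/3},\qquad0\le\bbE\log Z_t^0-\tf(0)t-\bbE X_t\le Ct^{1/3}.
\]
The second relation and the definition of $\tf(0)$ imply $\liminf\bbE X_t/t=0$. Iterating the first one gives
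\[
\bbE X_t\ge\liminf_{k\to\infty}2^{-k}\,\bbE X_{2^kt}-Ct^{1/3}\sum_{j\ge0}2^{-2j/3}\ge-C't^{1/3}.
\]
This proves (i). It also shows that $t^{-1}\bbE\log Z_t^0$ converges to $\tf(0)$. \qed

\end{document}
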